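# Matching Rules for All Convex Substitution Tilings

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove that every substitution on convex polytopes in $\mathbb R^d$, $d\ge 2$, can be enforced by finitely many marked prototiles and a finite nearest-neighbor rule. Nothing is assumed about how the tiles meet or how they are oriented, and the children of a tile may have different and incommensurable sizes. For convex tiles this removes the extra hypotheses from Goodman-Strauss' theorem, and carries it from the Euclidean group to the group of similarities. In particular, every generalized pinwheel tiling is forced by local rules, including the uncountably many in which infinitely many sizes occur. The rule positions neighboring supertiles only approximately. Exactness comes from the equality case of Minkowski's inequality.

## §1. Introduction

We show that a hierarchy of convex tiles can always be forced by local rules. Take finitely many convex polytopes, and dissect each one in any way into smaller similar copies of the polytopes. We construct a finite set of marked prototiles, and a finite list of the ways in which two of them may touch, so that the resulting hierarchical tilings obey the list and every tiling that obeys the list is hierarchical.

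Results of this kind begin with Robinson [Ro]. Mozes [M] treated substitutions on rectangular grids, and Radin [Ra] treated the pinwheel, whose tiles have infinitely many orientations. The general theorem is due to Goodman-Strauss [GS]. It applies to substitutions with a single expansion factor, provided that the tiles admit "hereditary" edges for which siblings meet edge-to-edge. Fernique and Ollinger [FO] and Vereshchagin [V] later gave simpler proofs under combinatorial hypotheses of their own.

Sadun [S] introduced a family $Til(z)$ of generalized pinwheel tilings, in which a right triangle is cut into five similar triangles of two sizes. He pointed out that Goodman-Strauss' theorem covers rational $z$, even when tiles slip past each other and meet in infinitely many ways. For irrational $z$ the triangle occurs in infinitely many sizes, and the theorem does not apply. Sadun proposed that in such cases tiles should be generated from prototiles by similarities, and not only by Euclidean motions. Smilansky and Solomon [SS] have since developed a general theory of these multiscale tilings. To our knowledge, no matching rules were known for incommensurable multiscale substitutions.

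The difficulty is to tell two neighboring supertiles their exact relative size and position. If they share a whole edge, the edge does this. Otherwise a corner of one may lie on a side of the other, at a point that no finite automaton can locate. When the scales are incommensurable the two supertiles do not even have a common level, and the tiles that face each other across their common side may have infinitely many size ratios.

Our rule does not try to transmit this information. It places siblings approximately, and it checks that their outer faces line up. We then prove that a dissection of a convex polytope is rigid under rescaling and translating its pieces, so the approximate placement was in fact exact.

The idea of passing information along the interior walls of each supertile comes from [Ro], [Ra] and [GS]. The rigidity theorem is a relative of the uniqueness theorems for dissections into squares, rectangles and other given shapes [D], [BSST], [Sch], [K]. Its use in place of an edge-to-edge hypothesis is the main new point. We do need convexity, so our theorem does not contain the non-convex cases of [GS].

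In §2 we give the definitions and state the theorem. In §3 we prove the rigidity theorem. In §4 we construct the marks and the rule, and in §5 we prove that they force the hierarchy. In §6 we draw consequences, in particular for $Til(z)$.

## §2. Definitions and statement of the theorem

Throughout, $d\ge 2$ and all polytopes are convex. We write $f^\circ$ for the relative interior of a face $f$. If $A\subset A'$ are polytopes and $f$ is a face of $A$, then $f^\circ$ lies in the relative interior of exactly one face of $A'$, possibly $A'$ itself. We call this face the *carrier* of $f$ in $A'$. Points have carriers in the same way. A *homothety* is a map $x\mapsto sx+t$ with $s>0$.

Two $d$-dimensional polytopes with disjoint interiors *touch* if they intersect, and *abut* if their intersection has dimension $d-1$. In a dissection of a polytope, any two pieces that contain a point $x$ are joined by a chain of pieces containing $x$ in which consecutive pieces abut. This is because a convex open set stays connected when finitely many faces of codimension 2 are removed.

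A *substitution* $\sigma$ is a finite set of $d$-dimensional polytopes, called prototiles, together with a dissection of each into at least two similar copies of prototiles, called its children. A copy of a prototile always comes with the similarity that produces it, so its faces and children have definite names. Its *size* is the dilation factor of that similarity.

To make a *supertile*, start with a copy of a prototile of size greater than 1. Keep replacing pieces of size greater than 1 by their children until none is left. The size of the supertile is the size of the copy we started with. A *$\sigma$-tiling* is a tiling of $\mathbb R^d$ in which every finite set of tiles lies in a supertile. A tiling is *hierarchical* if, for every $t$, it can be partitioned into supertiles of size at least $t$.

A *marked prototile* is a prototile that is dissected into finitely many polytopes, called *atoms*, each carrying a symbol. It may be used in any position and orientation, and in any size from a specified interval $(r,1]$ with $r>0$.

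When two atoms touch, their *contact type* consists of their two symbols and the list of pairs of faces $(f,f')$, one from each atom, with $f^\circ\cap f'^\circ\neq\emptyset$. A finite set of marked prototiles has only finitely many conceivable contact types. A *matching rule* is a list of permitted contact types. If $d\ge3$, a permitted type may also prescribe the angles between certain facets of the two atoms. A rule never prescribes a distance or a ratio of sizes.

**Theorem 1:** *For every substitution $\sigma$ there are a finite set of marked prototiles and a matching rule with the following properties.*

*1) Every $\sigma$-tiling can be marked so as to obey the rule.*

*2) Every tiling by marked tiles that obeys the rule becomes a hierarchical tiling when the marks are erased.*

A hierarchical tiling need not be a $\sigma$-tiling, since it may consist of several infinite supertiles. This happens in [GS] as well. We will see in §6 that such seams have density zero.

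## §3. A rigidity theorem for dissections

We write $|\cdot|$ for the volume of a polytope or the area of a facet, $n_\Phi$ for the outer unit normal of a facet $\Phi$, and $h_K(n)=\max_{x\in K}\langle n,x\rangle$. We use Minkowski's inequality [Sc, Theorem 7.2.1]. It says that for $d$-dimensional polytopes $P$ and $P'$,

$$\frac1d\sum_{\Phi}h_{P'}(n_\Phi)\,|\Phi|\ \ge\ |P|^{(d-1)/d}\,|P'|^{1/d},\tag{3.1}$$

where the sum is over the facets of $P$, and that equality holds only if $P'$ is homothetic to $P$.

**Theorem 2:** *Let the polytope $P$ be dissected into polytopes $C_j$. Let $A_j=s_jC_j+t_j$, with $s_j>0$, have disjoint interiors and lie in a polytope $P'$. Assume the following.*

*(i) Whenever $C_j$ and $C_l$ abut, the corresponding facets of $A_j$ and $A_l$ lie in a common hyperplane.*

*(ii) Whenever a facet of $C_j$ lies in a facet $\Phi$ of $P$, the corresponding facet of $A_j$ lies in the hyperplane $\langle n_\Phi,x\rangle=h_{P'}(n_\Phi)$.*

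*Then all the $s_j$ are equal and all the $t_j$ are equal.*

*Proof:* Define a vector field on $P$ by $V(x)=s_jx+t_j$ for $x\in C_j$. By (i), its normal component is the same on both sides of each interior contact. By (ii), its normal component on $\Phi$ is $h_{P'}(n_\Phi)$. The divergence theorem, (3.1) and Hölder's inequality give

$$\sum_js_j|C_j|=\frac1d\sum_\Phi h_{P'}(n_\Phi)|\Phi|\ \ge\ |P|^{\frac{d-1}d}|P'|^{\frac1d}\ \ge\ |P|^{\frac{d-1}d}\Big(\sum_js_j^d|C_j|\Big)^{\frac1d}\ \ge\ \sum_js_j|C_j|.$$

So all three inequalities are equalities. The first says that $P'$ is homothetic to $P$. The second says that the $A_j$ fill $P'$. The third says that the $s_j$ are equal, since $d\ge2$. After applying one homothety to all the $A_j$, we may assume that $P'=P$ and $s_j=1$.

Let $t(x)=t_j$ on $C_j$. The normal component of this field is continuous across contacts and vanishes on $\partial P$. The divergence theorem, applied to $|x|^2t(x)$, gives $\int_P\langle x,t(x)\rangle\,dx=0$. Since the $A_j$ dissect $P$,

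$$\int_P|x|^2dx=\sum_j\int_{C_j}|x+t_j|^2dx=\int_P|x|^2dx+\sum_j|C_j|\,|t_j|^2 .$$

Hence every $t_j$ is zero. ∎

## §4. The marks and the rule

We first replace $\sigma$ by a power. The *walls* of a prototile $P$ are the set $W(P)$ of interior points of $P$ that lie on the boundary of a child.

**Lemma 1:** *For $N$ large, the substitution $\tau=\sigma^N$ has two properties. Each child has at most $1/10$ the size of its parent. For each prototile $P$, some connected component of $W(P)$ has a closure that meets the relative interior of every facet of $P$.*

*Proof:* The first property is clear. For the second, let $Y$ be the union of the segments from one interior point of $P$ to the barycenters of the facets. Then $Y$ avoids the faces of codimension 2. For $N$ large, a child $C$ that meets $Y$ therefore meets $\partial P$, if at all, only in the relative interior of one facet. In that case $C\cap\partial P$ is a face of $C$. Either way, $\partial C\cap\operatorname{int}P$ is connected.

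Take the union of these connected sets over all children that meet $Y\cap\operatorname{int}P$. It is connected, because $Y\cap\operatorname{int}P$ is. Its closure meets the relative interior of each facet, because some child contains a final piece of each segment. ∎

Fix such a $\tau$, and for each $P$ call one such component the *main* component. From now on the words parent, child and generation refer to $\tau$. The descendants of a prototile after $n$ generations are its *cells of depth $n$*.

Fix an integer $k\ge2$, and let $\epsilon$ be the largest diameter of a cell of depth $k$. All constants below, including those in $O(\cdot)$, depend on $\tau$ but not on $k$. We take $k$ large enough for the finitely many estimates of §5.

We now mark a supertile. Let $S$ be the copy of a prototile from which it was made, and call $S$ and its descendants *nodes*. A tile that lies $n$ steps of $\sigma$ below $S$ is dissected by the nodes that lie $N\lceil n/N\rceil$ steps of $\sigma$ below $S$. We call these its *blocks*. They have a common parent, and this parent contains the tile. The *atoms* of the tile are the nodes $k$ generations below its blocks.

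**Records and states.** Let $g$ be a proper face of a node $A$. Its *owner* is the smallest node whose interior contains $g^\circ$. If there is no such node, the *record* of $g$ is a blank. Otherwise, let $D$ be the ancestor of $A$ that lies $k$ generations below the owner, or let $D=A$ if $A$ is not that deep. Identify the owner with its prototile, so that $D$ becomes a cell. The record of $g$ lists this prototile, this cell, and the carrier in $D$ of every face of $A$.

The *state* of $A$ consists of its prototile and the records of its proper faces. There are finitely many states.

The state of a child is determined by the state $s$ of its parent and its index $i$. To see this, let $g$ be a proper face of the child. If $g^\circ$ is interior to the parent, then the parent is the owner and the record is determined by $i$. Otherwise $g$ has the same owner as its carrier $g^+$ in the parent. If the cell in the record of $g^+$ has depth less than $k$, we replace it by its $i$-th child. If it has depth $k$, we keep it and compose the carrier maps.

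We call $\lambda=(s,i)$ the *label* of the child, and write $\delta(\lambda)$ for its state. The top node $S$ gets a special label, for which all the records are blank.

**Colors.** Let $x$ be a point on the boundary of an atom, not on $\partial S$. Then $x\in W(O)$ for exactly one node $O$. The *color* of $x$ has the state of $O$ as its first entry. If $x$ lies in the main component of $W(O)$, the color has the label of $O$ as a second entry. The color is constant on $g^\circ$ for each proper face $g$ of an atom.

The *symbol* of an atom consists of its state and the colors of its proper faces.

**The marked prototiles and the rule.** Our marked prototiles are those that occur, up to similarity, as tiles of marked supertiles that do not touch $\partial S$. They contain no blank records. We let each of them remember the labels of its blocks, although the rule does not refer to these. The labels determine the ratio $r$ of the size of the tile to the size of the piece from which $\sigma$ produced it. The permitted sizes of the tile are $(r,1]$. There are finitely many marked prototiles.

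The permitted contact types are those that occur between atoms of such tiles in marked supertiles. The angles that we prescribe are given in (C) below.

Suppose that atoms $a$ and $a'$ touch in a tiling that obeys the rule. Let $g$ and $g'$ be their smallest faces containing $a\cap a'$. Then $g^\circ$ meets $g'^\circ$, so in a marked supertile $g$ and $g'$ have the same owner. We therefore have:

**(A)** The atoms $a$ and $a'$ give the same color to each common point.

**(B)** The records of $g$ and $g'$ name cells $D$ and $D'$ of the same prototile. For each common point $x$, the records assign to the carriers of $x$ in $a$ and $a'$ two faces, of $D$ and $D'$, whose relative interiors meet. If $a$ and $a'$ abut, the faces assigned to $g$ and $g'$ are facets with opposite outer normals.

When $d\ge3$ we also prescribe:

**(C)** If these two records assign facets of $D$ and $D'$ to facets $F$ of $a$ and $F'$ of $a'$, then the outer normals of $F$ and $F'$ make the same angle as those of the assigned facets.

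Condition (C) holds in every marked supertile. Finally, let $g\subset g'$ be proper faces of a single atom. Since its symbol occurs in a marked supertile, we have:

**(D)** If the record of $g'$ places $g^\circ$ in the interior of the owner, then $g$ and $g'$ have the same color.

**(E)** If the record of $g'$ places $g'^\circ$ in the main component, then the color of $g'$ is $(\delta(\lambda),\lambda)$ for some label $\lambda$. Suppose also that $\lambda=(s,i)$, and that the record places $g^\circ$ in the relative interior of a facet of the owner that $\lambda$ declares to be inner. Then the color of $g$ has first entry $s$.

Here a facet of a child is called *inner* if it does not lie in the boundary of the parent.

*Proof of Theorem 1, part 1:* Take a finite set of tiles in a $\sigma$-tiling. These tiles, together with all the tiles that touch them, lie in a supertile. Marking that supertile marks our finite set in accordance with the rule. Each tile has finitely many possible markings, so a diagonal argument marks the whole tiling. ∎

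## §5. The rule forces the hierarchy

Fix a tiling that obeys the rule. Its tiles have sizes bounded above and below, so it is locally finite. By (A), every point on the boundary of an atom has a well-defined color.

**Definition:** A *sound node* is a copy $A$ of a prototile, together with a label $\lambda=(s,i)$, such that:

(S1) $A$ is a union of atoms. They are the leaves of a finite tree of subdivisions of $A$, each lies at least $k$ generations below $A$, and their states are those computed from $\delta(\lambda)$ along this tree.

(S2) On the relative interior of each facet of $A$ that $\lambda$ declares to be inner, the first entry of the color is $s$.

Let $P$ be the prototile named in $s$, and let $C_j$ be its children. We write $\pi_A$ for the similarity that identifies $A$ with $C_i$. We call $\pi_A^{-1}(P)$ the *claimed parent* of $A$, and we call its size the *reach* of $A$.

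The blocks are sound, and their reaches are bounded below. We will repeatedly merge sound nodes of nearly minimal reach into their claimed parents.

For Lemmas 2–5, let $\mathcal P$ be a partition of $\mathbb R^d$ into sound nodes, all of reach at least $\rho$. Let $A\in\mathcal P$ have label $(s,i)$ and reach at most $3\rho$. We use $\pi_A$ as coordinates. Then $A=C_i\subset P$, and every member of $\mathcal P$ has reach at least $1/3$.

**Lemma 2:** *Suppose that $C_j$ abuts $C_i$ in the hyperplane $H$. Then some $B\in\mathcal P$ with label $(s,j)$ abuts $A$ in $H$. The map $\pi_B$ preserves $H$ and each of its sides, and differs from the identity by $O(\epsilon)$.*

*Proof:* Let $Q=C_i\cap C_j$, and let $z$ be its barycenter. Choose a constant $c$ such that the ball of radius $2c$ about $z$ meets no other child, and meets $H$ only within $Q$.

The far side of $Q$ is covered by members of $\mathcal P$. So some $B\in\mathcal P$ abuts $A$ along a facet $\Psi'\subset H$ that contains $z$. The reach of $B$ is at least $1/3$, so its size is bounded below by a constant. By convexity, $\Psi'$ contains a $(d-1)$-dimensional ball $Z$ that lies within $c$ of $z$ and has radius bounded below by a constant.

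Almost every $y\in Z$ lies in the relative interiors of facets of abutting atoms $a\subset A$ and $a'\subset B$. By (S1), the record of this facet of $a$ names a cell $D$ of $P$ that has depth $k$ and contains $y$. By (S1) and (B), the record of this facet of $a'$ names a cell $D'$ of $P$ that has depth $k$ and meets $D$. Thus all of $D'$ lies within $2\epsilon$ of $y$.

Now let $D^*$ be the cell named by the record of $\Psi'$ in the state of $B$. If $D^*$ had depth $k$, we would have $D'=D^*$ for every $y$. Then $Z$ would have diameter at most $4\epsilon$, which is false for $\epsilon$ small.

So $D^*$ has depth less than $k$. The record then identifies $B$ with $D^*$ by a similarity $\pi$, and (S1) gives $\pi(y)\in D'$. Hence $|\pi(y)-y|\le2\epsilon$ on $Z$. By (B), the facet $\pi(\Psi')$ lies in $H$ and faces $C_i$, so $\pi$ preserves $H$ and its sides. A similarity with these properties differs from the identity by $O(\epsilon)$.

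If $D^*$ had depth at least 2, the claimed parent of $B$ would be the preimage under $\pi$ of the parent of $D^*$. Its size would be at most $1/10+O(\epsilon)$, which is less than $1/3$. Therefore $D^*$ is a child of $P$. It lies across $H$ from $C_i$ and comes within $2c$ of $z$, so it is $C_j$.

It follows that $\pi=\pi_B$, that $B$ has index $j$, and that $\Psi'$ is inner. Applying (S2) to $A$ and $B$ at the point $y$ shows that the label of $B$ is $(s,j)$. ∎

**Lemma 3:** *In Lemma 2, $\pi_B$ is a homothety.*

*Proof:* Let $R$ be the orthogonal part of $\pi_B$, and let $\nu$ be a unit normal of $H$. We know that $R\nu=\nu$ and $R=I+O(\epsilon)$. If $d=2$, this already gives $R=I$. For $d\ge3$ we must exclude a twist within $H$.

Choose a descendant $E$ of $C_i$ that has a facet $E\cap H$ inside $Q^\circ$. Choose $m$ larger than the depth of $E$, and so large that the cells of depth $m$, even when doubled, have diameter less than the distance from the barycenter of any facet of $E\cap H$ to the relative boundary of that facet. These choices do not depend on $k$, and we take $k>m$. For $\epsilon$ small, $E\cap H$ also lies in the relative interior of the facet $\Psi'$ of $B$.

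Let $\varrho$ be a facet of $E\cap H$. It lies in one other facet of $E$, whose outer normal we call $n$. The barycenter of $\varrho$ lies in some descendant $E'$ of $B$ for which $\pi_B(E')$ is a cell of depth $m$. The intersection of $E'$ with the affine span of $\varrho$ is a polytope inside $\varrho^\circ$. Let $x$ be one of its vertices. Then $x$ lies on $d-2$ facets of $E'$ whose outer normals $n_1,\dots,n_{d-2}$ form a basis of $\mathbb R^d$ together with $\nu$ and $n$.

Fix $l$. Choose an atom $a\subset E$ that contains $x$ and has a facet in the facet of $E$ with normal $n$. Choose an atom $a'\subset E'$ that contains $x$ and has a facet in the facet of $E'$ with normal $n_l$.

The smallest faces of $a$ and $a'$ that contain $a\cap a'$ lie in $H$ and contain $x$. Their carriers in $A$ and $B$ are therefore the two inner facets in $H$. So their records name the cells of $P$ of depth $k$ that contain $a$ and $\pi_B(a')$. Now (C) gives

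$$\langle n,n_l\rangle=\langle n,Rn_l\rangle,\qquad l=1,\dots,d-2.\tag{5.1}$$

Let $V$ be the hyperplane spanned by $\nu,n_1,\dots,n_{d-2}$. By (5.1) and $R\nu=\nu$, the unit vectors $n$ and $R^{-1}n$ have the same projection onto $V$. They are thus equal, or mirror images in $V$.

Also by (5.1), the basis $\nu,n,n_1,\dots,n_{d-2}$ has the same Gram matrix as $\nu,n,Rn_1,\dots,Rn_{d-2}$. The latter vectors are normals of cells of depth at most $m$, so they come from a finite set that does not depend on $k$. The distance from $n$ to $V$ is therefore bounded below by a constant. Since $R=I+O(\epsilon)$, the mirror image is excluded, and $Rn=n$.

As $\varrho$ varies, the vectors $n$ and $\nu$ span $\mathbb R^d$. Hence $R=I$. ∎

**Lemma 4:** *Suppose that $A$ has reach less than $2\rho$. Then every child $C_j$ of $P$ is a member of $\mathcal P$, with label $(s,j)$.*

*Proof:* Any two children are joined by a chain of abutting children. Apply Lemmas 2 and 3 along a spanning tree of this graph. There are boundedly many steps, and each changes the reach by a factor $1+O(\epsilon)$, so the reach stays below $3\rho$. We obtain members

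$$A_j=s_jC_j+t_j$$

of $\mathcal P$ with labels $(s,j)$, where $s_j=1+O(\epsilon)$, $t_j=O(\epsilon)$ and $A_i=C_i$.

Let $C_j$ and $C_l$ be any two abutting children. Lemma 2, applied to $A_j$, yields a member of $\mathcal P$ within $O(\epsilon)$ of $C_l$. It overlaps $A_l$, so it is $A_l$. Thus $A_j$ and $A_l$ abut along the facets that correspond to those of $C_j$ and $C_l$. This is hypothesis (i) of Theorem 2.

To verify (ii), fix a facet $\Phi$ of $P$ and put $n=n_\Phi$. Suppose that $C_j$ and $C_l$ abut and that $C_j\cap C_l$ meets $\Phi$. We claim that

$$h_{A_j}(n)=h_{A_l}(n).\tag{5.2}$$

Let $x$ maximize $\langle n,\cdot\rangle$ on $A_j\cap A_l$. Let $\phi_j$ and $\phi_l$ be the faces of $C_j$ and $C_l$ that correspond to the carriers of $x$ in $A_j$ and $A_l$. By linear programming duality, $n$ is the sum of a vector in the normal cone of $C_j$ at $\phi_j$ and a vector in the normal cone of $C_l$ at $\phi_l$. Here we have used that homotheties do not change normal cones.

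The polytope $A_j\cap A_l$ is covered by the intersections of abutting atoms, so some abutting atoms $a\subset A_j$ and $a'\subset A_l$ contain $x$. By (S1) and (B), there is a point $\xi\in\phi_j^\circ\cap\phi_l^\circ$. The decomposition of $n$ shows that $\xi$ maximizes $\langle n,\cdot\rangle$ on $C_j\cap C_l$. Hence $\xi\in\Phi$, and so $\phi_j$ and $\phi_l$ lie in $\Phi$. This means that $x$ maximizes $\langle n,\cdot\rangle$ on both $A_j$ and $A_l$, which proves (5.2).

The facet $\Phi$ is connected, and the children containing any one of its points are joined by chains of abutting children containing that point. So (5.2) shows that $h_{A_j}(n)$ has the same value $h_\Phi$ for all $C_j$ that meet $\Phi$. The remaining children are at a positive distance from the hyperplane of $\Phi$, so they have $h_{A_j}(n)<h_\Phi$ when $\epsilon$ is small. Hypothesis (ii) therefore holds for

$$P'=\{x:\langle n_\Phi,x\rangle\le h_\Phi\text{ for every }\Phi\}.$$

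By Theorem 2, the $A_j$ are the images of the $C_j$ under a single homothety. Since $A_i=C_i$, this homothety is the identity. ∎

**Lemma 5:** *In Lemma 4, the claimed parent $P$ is a sound node for a suitable label.*

*Proof:* The trees of the children combine into a tree for $P$. The states of all the atoms of $P$ are computed from $s$ along this tree. In particular, a face of an atom whose relative interior lies in $W(P)$ has its true record, with owner $P$.

We first show that the color is locally constant on $W(P)$. Let $x\in W(P)$, and let $y\in W(P)$ be close to $x$. Take an atom of $P$ that contains $y$, and let $g'$ be the carrier of $y$ in it. By local finiteness $x\in g'$, so $x$ has a carrier $g\subset g'$. By (D), $x$ and $y$ have the same color.

The main component therefore has a single color. By (E) it has the form $(\delta(\lambda),\lambda)$. By (S2) for the children, $\delta(\lambda)=s$. The label $\lambda$ is not the special top label, since otherwise the atoms along $\partial P$ would have blank records. So $\lambda=(s^+,i^+)$ for some $s^+$ and $i^+$, and (S1) holds for $P$ with this label.

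Let $\Phi$ be a facet of $P$ that $\lambda$ declares to be inner. By Lemma 1, some $x\in\Phi^\circ$ is a limit of points $y$ of the main component. Choose $g\subset g'$ as above. By (E), the color of $x$ has first entry $s^+$.

The record of $\Phi$ in the state $s=\delta(\lambda)$ places $\Phi^\circ$ in the interior of its owner. The records of the atoms of $P$ along $\Phi^\circ$ are computed from this one. So (D) shows, exactly as before, that the color is locally constant on $\Phi^\circ$. This proves (S2). ∎

*Proof of Theorem 1, part 2:* Start with the partition into blocks. Given a partition into sound nodes of reach at least $\rho$, apply Lemmas 4 and 5 to every member of reach less than $2\rho$.

The children found in Lemma 4 all have the same claimed parent, so any two of the resulting families are equal or disjoint. Replace each family by its parent. This parent is sound and has reach at least $10\rho$. We now have a partition into sound nodes of reach at least $2\rho$. Repeating this, we obtain nested partitions whose smallest members have sizes tending to infinity.

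Consider a member $S$ of one of these partitions, at a stage when all members are larger than any block. Each block in $S$ occurs in the tree of $S$ together with its claimed parent. That parent contains the tile of the block, and contains it as a descendant under $\sigma$, because this was so in the supertile from which the marked prototile was taken.

Hence $S$ is a union of tiles, each of which is a descendant of $S$ under $\sigma$. By the choice of permitted sizes, each tile has size at most 1 and was produced from a piece of size greater than 1. So these tiles form precisely the supertile made from $S$. ∎

## §6. Consequences

Let $r_0$ be the smallest ratio of the size of a child to the size of its parent under $\sigma$. A supertile of size greater than $t$ splits into supertiles with sizes in $(r_0t,t]$, provided that $r_0t\geq1$. A hierarchical tiling can therefore be partitioned into supertiles with sizes in this range, for every large $t$.

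**Corollary 1:** *In a tiling that obeys the rule, and for any $R$, the set of points $x$ such that the tiles meeting the ball of radius $R$ about $x$ do not lie in one supertile has density zero. Every translation-invariant probability measure on the tilings that obey the rule is carried by marked $\sigma$-tilings.*

*Proof:* Use the partition just described. The points within $R$ of the boundaries of its members have upper density $O(R/t)$, and $t$ is arbitrary. The second statement follows from Fubini's theorem. ∎

Next suppose that all children have the same ratio, and permit only tiles of size 1. Theorem 1 then becomes a statement about congruent copies.

**Corollary 2:** *Every substitution on convex polytopes with a single expansion factor is enforced, in the sense of Theorem 1, by a finite set of rigid marked tiles. No hereditary edges, edge-to-edge condition or finite local complexity is required.*

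Finally we return to [S]. The prototile is a right triangle with legs $a,b$, hypotenuse $c$ and angle $\theta=\sin^{-1}(a/c)$. It has four children of ratio $b/2c$ and one of ratio $a/c$, and $z=\ln(a/c)/\ln(b/2c)$. Our supertiles are the patches $e^{tL}T_0$ of [S, §5].

We use two results of [S]. If $z$ is irrational, the number of sizes in a supertile tends to infinity with the size of the supertile [S, proof of Theorem 3]. If $\theta/\pi$ is also irrational, then along any sequence of supertiles of growing size, the joint distribution of sizes and orientations converges to a measure $d\nu$ [S, Theorem 9]. This measure is uniform in the orientation and absolutely continuous in the size.

**Corollary 3:** *For every $z>0$, the hierarchy of $Til(z)$ is enforced by finitely many marked copies of one right triangle and a finite list of permitted contacts. If $z$ is irrational, every tiling that obeys the rule contains infinitely many sizes. If $\theta/\pi$ is also irrational, then in every such tiling the joint distribution of sizes and orientations in large discs converges to $d\nu$.*

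*Proof:* The first statement is Theorem 1 with $d=2$. The second holds because the tiling contains arbitrarily large supertiles.

For the third, fix a continuous test function and $\eta>0$. For $t$ large, the average of the function over any supertile with size in $(r_0t,t]$ is within $\eta$ of its integral against $d\nu$. A large disc is a union of such supertiles, apart from a negligible boundary layer. ∎

## §7. Conclusions

We have established the following.

1) Every substitution on convex polytopes in dimension at least 2 has finite matching rules. The rotations, the contraction ratios and the way in which the children meet are all arbitrary.

2) The rule needs to fix the relative positions and sizes of supertiles only approximately. In the plane it contains no metric information at all, beyond the shapes of the tiles and their permitted sizes. This explains how a finite rule can force infinitely many kinds of slippage: the offset along a fault line inside a supertile is determined by the convexity of that supertile.

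3) All the tilings $Til(z)$ are forced by local rules. A finite rule can thus force a continuous distribution of sizes, as well as a uniform distribution of orientations.

Two limitations remain. First, Theorem 2 is false for non-convex $P$, since the two rectangles that make up a Z-shaped polygon can slide along each other. We do not know whether Theorem 1 holds for every substitution on non-convex polytopes. Second, our rule is given by marks. The usual conversion of marks into bumps and dents does not work on sides that slip, and we do not know whether the irrational tilings $Til(z)$ can be forced by shape alone.
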